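\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Tc}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\bs}{\mathbf s}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\ap}[1]{^{\langle #1\rangle}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ad}{Ad}
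\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\avg}{avg}

\title{Very well approximable points in Cartesian powers of arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A\subset\R$ be any Borel set of positive Hausdorff dimension. We prove that, for $d\geq2$, the totally irrational very well approximable points of $A^d$ form a set of dimension at least $d\dimH A$, and that $A+A$ and $A\cdot A$ contain numbers of irrationality exponent greater than $2$. In particular, the conclusion of Roth's theorem fails in every Borel group of real numbers of positive dimension. No self-similarity, regularity or Fourier decay is assumed. The main step is an equidistribution theorem in the space of lattices, with an exponential rate, for products of measures satisfying only a weak non-concentration condition on a finite range of scales.
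\end{abstract}

\maketitle

\section{Introduction and statement of results}

In 1947 Hall \cite{Hall} showed that every real number is a sum of two numbers whose partial quotients are at most $4$. A sum, or a point of a Cartesian product, can therefore be much better approximable than its constituents. Hall's proof needs the Cantor sets involved to be thick. We show that a gain in approximability is forced by positive dimension alone.

For $\psi:\N\to(0,\infty)$ let
\[
\W_d(\psi):=\{x\in\R^d:\|qx-p\|_\infty<\psi(q)\text{ for infinitely many }(p,q)\in\Z^d\times\N\},
\]
and write $\W_d(\tau)$ when $\psi(q)=q^{-\tau}$. Let $\W_d^*(\tau)$ consist of the points of $\W_d(\tau)$ that are \emph{totally irrational}, that is, lie on no rational affine hyperplane. A point is \emph{very well approximable} if it belongs to $\W_d(\tau)$ for some $\tau>1/d$. Such points form a Lebesgue null set disjoint from the set $\Bad_d$ of badly approximable points.

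Wang and Wu \cite{WW} found the dimension of products of well approximable sets, and Hussain, Schleischitz and Ward \cite{HSW} found that of products of $\psi$-badly approximable sets. In these results the Diophantine conditions are imposed on the factors. Here we ask how well the points of the product can themselves be approximated.

For self-similar sets this is a problem of Mahler. After work of Khalil and Luethi \cite{KL} and Yu \cite{Yu} on sets of large dimension, B\'enard, He and Zhang \cite{BHZ1,BHZ2} proved Khintchine's theorem for self-similar measures; see \cite{AG,Shao,Zhang} for weights, images and self-affine products. Chen \cite{Chen} and He and Liao \cite{HL} deduced results on the dimension of the very well approximable points of a self-similar set. All of these works use the iterated function system. Datta and Jana \cite{DJ} dispense with it on the line, and their equidistribution theorem covers convolutions of Ahlfors regular measures of dimension greater than $39/64$.

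We assume neither structure nor large dimension. Put $N=\max\{d,2\}$. A map $F$ from an open subset of $\R^N$ to $\R^d$ is \emph{admissible} if it is $C^2$ and no $d\times d$ minor of its derivative vanishes anywhere. The basic example is
\[
\Pi(x)=x\quad(d\geq2),\qquad \Pi(x_1,x_2)=x_1+x_2\quad(d=1).
\]

\begin{theorem}\label{thm:main}
For every $d\in\N$ and $\delta>0$ there is $\tau_0>1/d$ with the following property. Let $A\subset\R$ be a Borel set with $\dimH A\geq\delta$, and let $F$ be admissible on a neighbourhood of $A^N$. Then for $1/d<\tau\leq\tau_0$,
\[
\dimH\{x\in A^N:F(x)\in\W_d^*(\tau)\}\geq N\dimH A-\frac{16(d+1)}{\delta}\Big(\tau-\frac1d\Big)>0.
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $A\subset\R$ be a Borel set with $\dimH A>0$.
\begin{enumerate}[label=\roman*)]
\item For $d\geq2$, the totally irrational very well approximable points of $A^d$ form a set of dimension at least $d\dimH A$.
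\item Each of $A+A$, $A-A$ and $A\cdot A$ contains an irrational number of irrationality exponent at least $2+c$, where $c>0$ depends only on $\dimH A$. In particular, none of these sets lies in $\Bad_1\cup\mathbb Q$.
\item If $A$ is a subgroup of $\R$ or of $\R^\times$, then $A$ itself contains such a number.
\end{enumerate}
\end{corollary}

\begin{proof}
For i) take $F=\Pi$ and let $\tau\to1/d$. For ii) apply the theorem to $A\setminus\{0\}$ with $\tau=\tau_0$ and $F=x_1\pm x_2$ or $F=x_1x_2$. Statement iii) is a special case of ii).
\end{proof}

\begin{remark}
Borel subgroups of $\R$ exist in every dimension \cite{EV}, so these statements do not come from any growth of dimension under addition. The middle-third Cantor set is a bi-Lipschitz image of a square $A^2$ under $x_1+x_2/3$. Thus Theorem~\ref{thm:main} also recovers the fact that its very well approximable points have full dimension, which was conjectured in \cite{LSV} and is known by \cite{Chen,HL}.
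\end{remark}

\begin{remark}
One factor is not enough, as $A=\Bad_1$ shows. Nor is it enough for $A$ to be uncountable: by Mycielski's theorem \cite{Myc} there is a perfect set $A$ such that $\Pi(A^N)$ misses $\W^*_d(\tau)$ for all $\tau>1/d$. Finally, $c$ must tend to $0$ with the dimension. Indeed, if $A$ has box dimension $\delta$ and $2\delta+2/(1+\tau)<1$, then $\W_1(\tau)-(A+A)$ is null by the Jarn\'ik--Besicovitch theorem and Tricot's inequality \cite{Tri}. Hence $A'+A'$ misses $\W_1(\tau)$ for almost every translate $A'$ of $A$.
\end{remark}

We also obtain a form of the divergence half of Khintchine's theorem.

\begin{theorem}\label{thm:div}
Let $\mu_1,\dots,\mu_N$ be compactly supported probability measures on $\R$ with $\mu_i(J)\ll|J|^\delta$ for all intervals $J$, where $\delta>0$. Let $F$ be admissible near the support of $\mu=\prod_i\mu_i$. Suppose that $q\psi(q)^d$ is non-increasing and $\sum_q\psi(q)^d=\infty$.
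\begin{enumerate}[label=\roman*)]
\item If $\mu_1=\dots=\mu_N$, then $\mu(F^{-1}\W_d(\psi))\geq c(d,\delta)>0$.
\item If every $\mu_i$ is Ahlfors regular, then $\mu(F^{-1}\W_d(\psi))=1$.
\end{enumerate}
\end{theorem}

Both theorems rest on a statement about the space $X=\SL_{d+1}(\R)/\SL_{d+1}(\Z)$ of unimodular lattices. Let $m_X$ be its invariant probability measure, let $\hgt(y)=\max\{1,|w|^{-1}:0\neq w\in y\}$, and put
\[
a_t=\begin{pmatrix}2^{t/(d+1)}I_d&0\\0&2^{-td/(d+1)}\end{pmatrix},\qquad u(x)=\begin{pmatrix}I_d&x\\0&1\end{pmatrix}.
\]
Call a real random variable $x$ \emph{$(\alpha,\eta,t)$-spread} if its probability space has increasingly fine finite partitions $\F_s$, $0\leq s\leq2t$, and $\F_s$-measurable variables $x\ap s$, such that $\F_0$ is trivial, $x\ap0=0$, $|x-x\ap s|\leq2^{-s}$ and
\begin{equation}\label{eq:spread}
\PP(x\in J\mid\F_s)\leq2^{\eta t}(2^s|J|)^\alpha\qquad\text{for all intervals $J$ with }|J|\geq2^{-2t}.
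\end{equation}

\begin{theorem}\label{thm:equi}
For every $d\in\N$ and $\alpha>0$ there is $\eta>0$ with the following property. Let $t\geq1/\eta$, let $x_1,\dots,x_N$ be independent and $(\alpha,\eta,t)$-spread, and let $y\in X$ satisfy $\hgt(y)\leq2^{\eta t}$. Then for every bounded Lipschitz $f:X\to\R$,
\[
\Big|\E f\big(a_tu(\Pi(x_1,\dots,x_N))y\big)-\int f\,dm_X\Big|\leq2^{-\eta t}\|f\|_{\Lip}.
\]
\end{theorem}

\begin{remark}
Because of the factor $2^{\eta t}$ in \eqref{eq:spread}, every set of positive dimension has spread pieces. Two unrelated sets may have them on disjoint ranges of scales, much as the coordinates take turns in \cite{WW,HSW}. This is why the factors in Theorem~\ref{thm:main} are equal. We do not know whether $A+B\subset\Bad_1$ is possible for two different sets of positive dimension.
\end{remark}

The proof of Theorem~\ref{thm:equi} follows the scheme of \cite{BH,BHZ1,BHZ2}, in which a projection theorem raises the dimension of a measure on $X$ until mixing can be applied. Our bookkeeping is in the spirit of the entropy averages of \cite{HS}. The steps are these.
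\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.3em]
\item \emph{Active coordinate:} We reveal $x_N$ a little at a time. This drives a random walk, with dependent steps, in a copy of $\SL_2(\R)$.
\item \emph{Passive coordinates:} The other coordinates stay hidden and define a measure on $X$ which the walk moves around. Their independence from $x_N$ replaces self-similarity.
\item \emph{Growth:} The information of this measure, averaged over scales, is bounded and almost never decreases. It increases unless the measure is nearly full along the directions generated by the passive coordinates. For $d\geq2$ these directions span only a horospherical subgroup, and a second flow is used to reach the rest of $X$.
\item \emph{Common windows:} We find ranges of scales on which all the factors are spread, use Theorem~\ref{thm:equi} there to produce good approximations, and repeat to build a Cantor set.
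\end{enumerate}

\noindent\textbf{Notation:} Logarithms are to base $2$. We write $\mathfrak g=\mathfrak{sl}_{d+1}(\R)$ and $n=\dim\mathfrak g$. The metric on $X$ comes from a right-invariant Riemannian metric, and $\|f\|_{\Lip}$ is $\sup|f|$ plus the Lipschitz constant. A half-open dyadic cube $D$ of \emph{level} $s$ has side $|D|=2^{-s}$, and $[Y]_s$ is the cube of level $\lfloor s\rfloor$ containing $Y$.

\section{Preliminaries}

\subsection{Two known theorems}
The injectivity radius of $X$ at $y$ is $\gg\hgt(y)^{-d-1}$. The first result we need is exponential mixing. It is usually stated with Sobolev norms, and the form below follows by mollifying.

\begin{theorem}[{cf. \cite[\S3]{KM}}]\label{thm:mix}
There is $\kappa=\kappa(d)>0$ such that for $g\in\SL_{d+1}(\R)$,
\[
\Big|\int f_1(gy)f_2(y)\,dm_X(y)-\int f_1\,dm_X\int f_2\,dm_X\Big|\ll\|g\|^{-\kappa}\|f_1\|_{\Lip}\|f_2\|_{\Lip}.
\]
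\end{theorem}

The second is Bourgain's projection theorem. The sources fix the exponent of $\#E$, and the uniform version follows by compactness.

\begin{theorem}[{\cite{Bou}, \cite[Theorem 1]{He}}]\label{thm:proj}
For $m\geq2$ and $\chi>0$ there is $\gamma>0$ such that the following holds for large $\theta$. Let $E\subset[0,1]^m$ be $2^{-\theta}$-separated with $0<\#E\leq2^{(m-\chi)\theta}$, and let $\nu$ be a probability measure on the unit sphere. Suppose that for all $\rho\geq2^{-\theta}$ every ball of radius $\rho$ contains at most $2^{\gamma\theta}\rho^\chi\#E$ points of $E$, and the $\rho$-neighbourhood of every linear hyperplane has $\nu$-measure at most $2^{\gamma\theta}\rho^\chi$. Then for all $v$ outside a set of $\nu$-measure $2^{-\gamma\theta}$, and all $E'\subset E$ with $\#E'\geq2^{-\gamma\theta}\#E$, at least $2^{\gamma\theta}(\#E)^{1/m}$ intervals of length $2^{-\theta}$ are needed to cover $v\cdot E'$.
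\end{theorem}

\subsection{Information}
We shall work with a sequence of probability spaces along which $t\to\infty$. An event is \emph{rare} if its probability is at most $2^{-ct}$ for some $c>0$ and all large $t$. For random variables, $U\lesssim V$ means that $\{U>V+\eps t\}$ is rare for every $\eps>0$. Any fixed number of such inequalities may be combined.

For discrete variables or partitions, $\iota(\sA\mid\sB)$ is the random variable equal to $-\log\PP(\sA=a\mid\sB=b)$ on $\{\sA=a,\sB=b\}$. It satisfies
\begin{equation}\label{eq:chain}
\iota(\sA,\sB\mid\sC)=\iota(\sB\mid\sC)+\iota(\sA\mid\sB,\sC),\qquad \iota(\sA\mid\sB,\sC)\lesssim\iota(\sA\mid\sC).
\end{equation}
The second relation is Markov's inequality, since $\E\,2^{\iota(\sA\mid\sB,\sC)-\iota(\sA\mid\sC)}\leq1$. A union bound gives the \emph{counting rule}: if, outside a rare event, each value of $\sB$ is compatible with at most $2^s$ values of $\sA$, then $\iota(\sA\mid\sB)\lesssim s$.

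We say that $\sB$ \emph{controls} $\sA$ if $\iota(\sA\mid\sB)\lesssim0$. In that case \eqref{eq:chain} gives $\iota(\sA)\lesssim\iota(\sB)$ and $\iota(\sC\mid\sB)\lesssim\iota(\sC\mid\sA)$, and the same holds under any further conditioning.

\section{Equidistribution of the product measure}

Suppose that Theorem~\ref{thm:equi} is false for some $d$ and $\alpha$. Then there is a sequence of counterexamples with $\eta\to0$ and $t\to\infty$, and we realise each on the product of the $N$ probability spaces. We shall show that along this sequence the error is at most $2^{-ct}\|f\|_{\Lip}$ for some $c>0$, which is a contradiction.

In this section all times and scales $\ell,\sigma,\theta,S,s$ are fixed rational multiples of $t$. Constants in $O(\cdot)$ do not depend on these multiples.

\subsection{Active and passive coordinates}
Put $k=N-1$, $x=(x_1,\dots,x_k)$ and $z=x_N$. From now on $\F_\ell$ denotes the partition attached to the active coordinate $z$. Define
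\begin{gather*}
v(x)=u(x_1e_1+\dots+x_ke_k),\qquad h(z)=u(ze_d),\\
b_\theta=\diag(I_{d-1},2^{\theta/2},2^{-\theta/2}),\qquad c_\sigma=\diag\big(2^{2\sigma/(d+1)}I_{d-1},2^{-(d-1)\sigma/(d+1)}I_2\big).
\end{gather*}
Then $u(\Pi(x,z))=v(x)h(z)$ for every $d$. The elements $h(z)$ and $b_\theta$ lie in the lower right copy $H$ of $\SL_2(\R)$, which commutes with $c_\sigma$. Let $\beta=1/(4d+4)$. For $(1-\beta)t\leq\ell\leq t$ and $0\leq\sigma\leq\beta t$ set
\[
y_\ell^\sigma=g\,v(x)h(z\ap\ell)y,\qquad g=c_{-\sigma}b_{\ell-t}a_t.
\]
Conjugation by $g$ multiplies the argument of $h$ by $2^\ell$, and that of $v$ by $2^{\ell'}$ for some $\ell'\in[t/2,t]$. The first $d$ diagonal entries of $g$ are at least $2^{2\beta t}$. We have
\begin{equation}\label{eq:walk}
y^\sigma_{\ell+\theta}=b_\theta h(r)y^\sigma_\ell,\qquad r=2^\ell(z\ap{\ell+\theta}-z\ap\ell)\in[-2,2].
\end{equation}
Given $\F_\ell$, the point $y_\ell^\sigma$ is independent of $\F_{\ell+\theta}$, and \eqref{eq:spread} gives
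\begin{equation}\label{eq:r}
\PP(r\in J\mid\F_\ell)\leq2^{o(t)}|J|^\alpha\qquad(|J|\geq2^{-\theta}).
\end{equation}

The next proof adapts an argument of Eskin, Margulis and Mozes \cite{EMM}.

\begin{lemma}\label{lem:height}
We have $\log\hgt(y_\ell^\sigma)\lesssim0$.
\end{lemma}

\begin{proof}
Fix $L\in\N$, put $T=t/L$, and for $0\leq j\leq L$ let
\[
\Lambda_j=g^{j/L}v(x\ap{j\ell'/L})h(z\ap{j\ell/L})y .
\]
Then $\Lambda_0=y$, the lattice $\Lambda_L$ is at bounded distance from $y^\sigma_\ell$, and $\Lambda_{j+1}=g^{1/L}u(\xi_j)\Lambda_j$ with $\xi_j\in\R^d$ bounded. Condition on the partitions that determine $\Lambda_j$. Fixing all coordinates but one and using \eqref{eq:spread}, we see that $\xi_j$ lies within $\rho\geq2^{-T/2}$ of a given hyperplane with probability at most $2^{o(t)}\rho^\alpha$.

Let $0\neq w=w_1+w_2\wedge e_{d+1}\in\bigwedge^i\R^{d+1}$, where $1\leq i\leq d$ and $w_1,w_2\in\bigwedge\R^d$. The component of $u(\xi)w$ in $\bigwedge^i\R^d$ is $w_1+w_2\wedge\xi$. This is an affine function of $\xi$ with a coefficient $\gg|w|$, and $g^{1/L}$ expands it by at least $2^{2\beta T}$. Hence
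\begin{equation}\label{eq:expand}
|g^{1/L}u(\xi_j)w|\geq|w|\quad\text{outside a rare event, with a bound uniform in $w$.}
\end{equation}

Let $R=2^{O(T)}>1$ bound the norms of $(g^{1/L}u(\xi_j))^{\pm1}$ on all exterior powers. For a sublattice $\Delta$ of rank $i$ put $\phi(\Delta)=R^{2i(d+1-i)}\operatorname{covol}(\Delta)$, and let $\phi_j$ be the minimum of $\phi$ over the sublattices of $\Lambda_j$ of all ranks $0\leq i\leq d+1$. Covolume is submodular, so distinct primitive $\Delta,\Delta'$ of equal rank satisfy
\[
\phi_j^2\leq\phi(\Delta\cap\Delta')\phi(\Delta+\Delta')\leq R^{-4}\phi(\Delta)\phi(\Delta').
\]
Thus at most one primitive sublattice of each rank has $\phi(\Delta)\leq R\phi_j$. Applying \eqref{eq:expand} to these gives $\phi_{j+1}\geq\phi_j$ outside a rare event. By Minkowski's theorem $\phi_0\geq2^{-o(t)}$, so $\log\hgt(\Lambda_L)\lesssim2d\log R=O(t/L)$. Since $L$ is arbitrary, the lemma follows.
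\end{proof}

\subsection{Local coordinates}
We decompose $\mathfrak g=V_0\oplus V_1\oplus V_2\oplus V_3$ under $H$. If $d=1$, let $V_0=\mathfrak g$ and $m_0=3$, the other summands being zero. If $d\geq2$, let $V_0$ be spanned by the elementary matrices $E_{j,d},E_{j,d+1}$ with $j<d$, and let $m_0=2$. In this case $V_1$ is the centraliser of $H$, $V_2$ is the transpose of $V_0$, and $V_3$ is the Lie algebra of $H$. Put $m_j=j$ for $j\geq1$.

Each $V_j$ is a sum of irreducible modules of dimension $m_j$. We may therefore identify it with a space of vector-valued polynomials of degree less than $m_j$, in such a way that the coordinates of $\Ad(b_\theta h(r))Y$ are the rescaled derivatives
\begin{equation}\label{eq:poly}
2^{\lambda_i\theta}Y^{(i)}(r),\qquad\lambda_i=\tfrac12(m_j-1)-i,\qquad0\leq i<m_j.
\end{equation}
Write $\pi_r^iY=(Y(r),\dots,Y^{(i-1)}(r))$. The polynomials in $V_0$ have $k$ components, and the passive direction $E_{j,d+1}$ lies in the $j$th.

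For each $s$ fix a maximal $2^{-s}$-separated subset of $X$, and let $P_s(y')$ be a point of it nearest to $y'$. Fix $0<S\leq\beta t/2$. If the injectivity radius at $P_S(y')$ is at least $2^{-S/2}$, write $y'=\exp(Y(y'))P_S(y')$ with $|Y(y')|\ll2^{-S}$. Otherwise set $Y(y')=0$. By Lemma~\ref{lem:height}, an exponentially small injectivity radius is rare for all the points we consider, and we ignore this case. A ball of radius $O(2^{-S})$ meets $O(1)$ fibres of $P_S$. Two points $y'$ and $y''=\exp(Z)y'$ of the same fibre, with $|Z|\ll2^{-S}$, satisfy
\begin{equation}\label{eq:bch}
Y(y'')-Y(y')=Z+O(2^{-2S}).
\end{equation}

Fix $\sigma$ and write $y_\ell=y_\ell^\sigma$ and $Y=Y(y_\ell)=(Y_0,\dots,Y_3)$. For $\bs=(s_0,\dots,s_3)\in[S,2S]^4$ put $[Y]_\bs=([Y_j]_{s_j})_j$ and
\[
K_\ell(\bs)=\iota\big(P_S(y_\ell),[Y]_\bs\mid\F_\ell\big).
\]
Let $\Delta_jK_\ell(\bs)\geq0$ be the increase of $K_\ell$ when $s_j$ is replaced by $s_j+\theta$. By the counting rule,
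\begin{equation}\label{eq:lip}
0\leq K_\ell(\bs)\lesssim2nS,\qquad|K_\ell(\bs)-K_\ell(\bs')|\lesssim n\|\bs-\bs'\|_\infty.
\end{equation}

\begin{lemma}\label{lem:proj}
Let $\bs\in[S,2S-\theta]^4$, let $0<i<m_j$, and let $r$ be as in \eqref{eq:walk}. Then
\begin{equation}\label{eq:sub}
\iota\big([\pi_r^iY_j]_{s_j+\theta}\mid\F_{\ell+\theta},P_S(y_\ell),[Y]_\bs\big)\gtrsim\frac i{m_j}\Delta_jK_\ell(\bs).
\end{equation}
Moreover, for each $\eps>0$ there is $\gamma'=\gamma'(d,\alpha,\eps)>0$ such that, when $(j,i)=(0,1)$, we may add $\gamma'\theta$ to the right side on the event $\Delta_0K_\ell(\bs)\leq(\dim V_0-\eps)\theta$.
\end{lemma}

\begin{proof}
Write $m=m_j$, $s=s_j$ and $\sA=(\F_\ell,P_S(y_\ell),[Y]_\bs)$. By independence, conditioning further on $\F_{\ell+\theta}$ does nothing except freeze $r$.

\emph{The first statement.} Take copies $r_1,\dots,r_m$ of $r$ which, given $\F_\ell$, are independent of each other and of $x$. Condition on them and on $\sA$. By \eqref{eq:r}, for any $\eps'>0$ it is rare for two copies to be within $2^{-\eps't}$. Put $Z_p=[\pi^i_{r_p}Y_j]_{s+\theta}$. We claim that
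\begin{equation}\label{eq:han}
\iota(Z_1)+\dots+\iota(Z_m)\gtrsim i\cdot\iota([Y_j]_{s+\theta})=i\,\Delta_jK_\ell(\bs).
\end{equation}
If $i=1$, this holds because the $Z_p$ together control $[Y_j]_{s+\theta}$, by interpolation. Otherwise $i=2$ and $m=3$. Expand $Y_j$ in the basis $(\,\cdot-r_p)^2$, and let $w_p$ be the cube of level $s+\theta$ containing the $p$th coefficient. Then $Z_p$ controls the two $w_q$ with $q\neq p$, and $(w_1,w_2,w_3)$ controls $[Y_j]_{s+\theta}$. By \eqref{eq:chain},
\[
\iota(w_1,w_2)+\iota(w_1,w_3)+\iota(w_2,w_3)\gtrsim\iota(w_1,w_2,w_3)+\iota(w_1)+\iota(w_2,w_3)\gtrsim2\iota(w_1,w_2,w_3),
\]
which proves \eqref{eq:han}. So it is rare for \eqref{eq:sub} to fail by $\eps't$ for all $m$ copies at once. By Jensen's inequality the probability of this is at least the $m$th power of the probability of failure for one copy. This proves \eqref{eq:sub}.

\emph{Reduction of the second statement.} Let $U_1,\dots,U_k$ be the components of $Y_0$, and put
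\[
\sA_p=\big(\sA,[U_1]_{s+\theta},\dots,[U_{p-1}]_{s+\theta}\big),\qquad\iota_p=\iota([U_p]_{s+\theta}\mid\sA_p).
\]
Then $\sum_p\iota_p=\Delta_0K_\ell(\bs)$, and the left side of \eqref{eq:sub} is $\gtrsim\sum_p\iota([U_p(r)]_{s+\theta}\mid\sA_p,r)$. The argument above shows that the $p$th term is $\gtrsim\iota_p/m$. It suffices to improve this by $\gamma'\theta$ on the event $\iota_p\leq(m-\eps/k)\theta$.

\emph{Non-concentration.} We first show that
\begin{equation}\label{eq:passive}
\iota([U_p]_{s+s'}\mid\sA_p)\gtrsim\alpha s'\qquad(0\leq s'\leq\theta).
\end{equation}
Let $\sB$ consist of $\F_\ell$, the partition of $x_p$ at time $\ell'+s$, and the partitions of the other passive coordinates at time $2t$. On an atom of $\sB$ we have $y_\ell=\exp(\xi E_{p,d+1}+O(2^{-t}))y^*$, where $y^*$ is fixed and $\xi=2^{\ell'}(x_p-x_p\ap{\ell'+s})=O(2^{-s})$. By \eqref{eq:bch}, $\sB$ controls $\sA_p$, and each atom of $(\sB,\sA_p,[U_p]_{s+s'})$ confines $x_p$ to an interval of length $O(2^{-\ell'-s-s'})$. Hence by \eqref{eq:spread},
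\[
\iota([U_p]_{s+s'}\mid\sA_p)\gtrsim\iota([U_p]_{s+s'}\mid\sA_p,\sB)\gtrsim\iota([U_p]_{s+s'},\sA_p\mid\sB)\gtrsim\alpha s'.
\]

\emph{The gain.} Take $\gamma$ from Theorem~\ref{thm:proj} with $\chi=\frac12\min\{\alpha,\eps/k\}$. On an atom of $\sA_p$, rescale the law of $[U_p]_{s+\theta}$ to a measure $\lambda$ on a grid of spacing $\asymp2^{-\theta}$ in $[0,1]^m$. Call a grid point $w$ \emph{thin} if $\lambda([w]_{s'})\leq2^{\gamma\theta/10-\alpha s'}$ for all $s'\leq\theta$. Applying \eqref{eq:passive} to a fine finite set of $s'$ shows that it is rare not to be thin.

For an integer $0\leq q\leq(m-\eps/k)\theta$, let $E_q$ be the set of thin points with mass in $(2^{-q-1},2^{-q}]$. It is rare to lie in an $E_q$ with $\lambda(E_q)<2^{-\gamma\theta/10}$. Any other $E_q$ satisfies $2^{q-\gamma\theta/10}\leq\#E_q\leq2^{q+1}$, and has $O(2^{\gamma\theta/5}\rho^\alpha\#E_q)$ points in each ball of radius $\rho\geq2^{-\theta}$. A polynomial of degree at most $2$ and norm $1$ has modulus at most $\rho$ on $O(1)$ subintervals of $[-2,2]$ of length $O(\rho^{1/2})$. So by \eqref{eq:r}, Theorem~\ref{thm:proj} applies to $E_q$ and the functionals $w\mapsto w(r)$.

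For a given $r$, call a dyadic interval of level $\lfloor\theta\rfloor$ \emph{heavy} if its preimage under $w\mapsto w(r)$ has $\lambda$-mass at least $2^{-q/m-\gamma\theta/2}$. There are at most $2^{q/m+\gamma\theta/2}=o(2^{\gamma\theta}(\#E_q)^{1/m})$ heavy intervals. For $r$ outside a set of probability $2^{-\gamma\theta}$, they therefore capture fewer than $2^{-\gamma\theta}\#E_q$ points of $E_q$. Summing over $q$, it is rare to lie in some $E_q$ and project into a corresponding heavy interval. This gives the improvement with $\gamma'=\gamma/2$.
\end{proof}

\subsection{Growth of information}
From now on $\theta\leq S/8$ is taken to divide $S/4$ and the lengths of the time intervals in use. Let $\Phi_\ell$ be the average of $K_\ell(\bs)$ over the grid $\big([\frac54S,\frac32S)\cap\frac\theta2\Z\big)^4$, and put
\[
Q_\ell=\iota\big([Y_0]_{3S/2}\mid\F_\ell,P_S(y_\ell),[Y_0]_{5S/4}\big).
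\]
We write $\avg_\ell$ for the average over the progression of step $\theta$ in $[(1-\beta)t,(1-\beta/2)t)$ that starts at the left endpoint.

\begin{lemma}\label{lem:growth}
We have
\begin{equation}\label{eq:mono}
\Phi_{\ell+\theta}\gtrsim\Phi_\ell-O(\theta^2/S).
\end{equation}
If $0<\eps<1$, and $S/t$ and $\theta/S$ are small enough in terms of $d,\alpha,\eps$, then
\begin{equation}\label{eq:full0}
\avg_\ell Q_\ell\gtrsim\tfrac14S(\dim V_0-2\eps).
\end{equation}
\end{lemma}

\begin{proof}
Condition on $\F_{\ell+\theta}$ and put $g'=b_\theta h(r)$. The pair $(P_S(y_{\ell+\theta}),[Y(y_{\ell+\theta})]_\bs)$ determines $y_{\ell+\theta}$ up to a factor $\exp(Z)$ with $|Z_j|\ll2^{-s_j}$. It thus determines $y_\ell$ up to a factor $\exp(\Ad(g')^{-1}Z)$. As $\|\Ad(g')^{\pm1}\|\ll2^\theta$, it follows from \eqref{eq:bch} that this pair controls $(P_S(y_\ell),[\Ad(g')Y]_\bs)$.

By \eqref{eq:poly}, the pair therefore controls each of the following variables, which we reveal in order. First come $P_S(y_\ell)$ and $[Y]_{\bs^-}$, where $s_j^-=s_j-\frac12(m_j-1)\theta$. Then, for each $j$ in turn and for $i=m_j-1,\dots,1$, comes $[\pi_r^iY_j]_{s_j+\lambda_i\theta+\theta}$. Let $\bs(j,i)$ have $j$th entry $s_j+\lambda_i\theta$ and other entries $s_{j'}+\theta$. Everything revealed before step $(j,i)$ is controlled by $(P_S(y_\ell),[Y]_{\bs(j,i)})$. So \eqref{eq:chain} and Lemma~\ref{lem:proj} give
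\begin{equation}\label{eq:step}
K_{\ell+\theta}(\bs)\gtrsim K_\ell(\bs^-)+\sum_{j=0}^3\sum_{i=1}^{m_j-1}\frac i{m_j}\Delta_jK_\ell(\bs(j,i))+\gamma'\theta\,\mathbf 1_{B(\bs)},
\end{equation}
where $B(\bs)$ is the event $\Delta_0K_\ell(\bs(0,1))\leq(\dim V_0-\eps)\theta$.

Now average over the grid. Shifting it by a bounded number of steps changes a proportion $O(\theta/S)$ of its points. By \eqref{eq:lip}, this changes the average of a difference of $K_\ell$ at neighbouring points by $\lesssim O(\theta^2/S)$. Since $\sum_{i<m_j}i/m_j=\frac12(m_j-1)$, the double sum in \eqref{eq:step} cancels the loss in passing from $\bs$ to $\bs^-$, up to this error. Hence
\[
\Phi_{\ell+\theta}\gtrsim\Phi_\ell+\gamma'\theta p_\ell-O(\theta^2/S),
\]
where $p_\ell$ is the proportion of $\bs$ for which $B(\bs)$ holds. This proves \eqref{eq:mono}. Summing over $\ell$ and using \eqref{eq:lip} gives
\[
t\avg_\ell p_\ell\lesssim O(S+t\theta/S)/\gamma'.
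\]
The average of $\Delta_0K_\ell(\bs(0,1))$ is at least $(1-p_\ell)(\dim V_0-\eps)\theta$. By telescoping in $s_0$ and \eqref{eq:chain}, it is also $\lesssim\frac{4\theta}S(Q_\ell+O(\theta))$. These three estimates give \eqref{eq:full0}.
\end{proof}

\subsection{Full dimension in $X$}
Put $I_\ell(s)=\iota(P_s(y_\ell^0)\mid\F_\ell)$.

\begin{lemma}\label{lem:full}
For every $\eps>0$ there is $s\in(0,\beta t]$ such that $I_{t-s/2}(s)\gtrsim(n-\eps)s$.
\end{lemma}

\begin{proof}
We first find $s\in(0,\beta t]$ and $\theta$ with
\begin{equation}\label{eq:avgfull}
\avg_\ell I_\ell(s)\gtrsim(n-O(\eps))s.
\end{equation}

If $d=1$, then $V_0=\mathfrak g$ and $Q_\ell\lesssim I_\ell(\frac32S)-I_\ell(\frac54S)$. Apply \eqref{eq:full0}, with a common $\theta$, at the scales $(5/6)^iS$ for $0\leq i<i_0$, where $(5/6)^{i_0}\leq\eps$. The sum telescopes and gives \eqref{eq:avgfull} with $s=\frac32S$.

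Let $d\geq2$. Put $s=\kappa'S$, with $\kappa'=\kappa'(d)>0$ small, and apply \eqref{eq:full0} with $\sigma=\frac32S-s$. Fix the values $p=P_S(y_\ell^\sigma)$, $D=[Y_0]_{5S/4}$ and $p'=P_s(y_\ell^0)$. We count the cubes $[Y_0]_{3S/2}\subset D$ compatible with them.

Let $w$ be any point of such a cube. Then $y_\ell^\sigma=\exp(Z)\exp(w)p$ with $|Z|\ll2^{-S}$ and $|Z_0|\ll2^{-3S/2}$. The map $\Ad(c_\sigma)$ multiplies the abelian algebra $V_0$ by $2^\sigma$ and does not expand $V'=V_1+V_2+V_3$. Since $y^0_\ell=c_\sigma y_\ell^\sigma$, the point $c_\sigma\exp(w)p$ lies within $O(2^{-s})$ of $p'$. Fix $w_0\in D$ and write $w=w_0+2^{-5S/4}w'$, so that $w'$ is bounded and
\[
c_\sigma\exp(w)p=c_{S/4-s}\exp(w')p'',\qquad p''=c_{5S/4}\exp(w_0)p.
\]
The point $p''$ is at bounded distance from $y_\ell^{\sigma-5S/4}$, so Lemma~\ref{lem:height} applies to it.

Cut the range of $w'$ into cubes of side $\asymp2^{-s}$. For one of them, thicken the points $\exp(w')p''$ by the exponential of the $2^{-s}$-ball of $V'$. This parametrises, with Jacobian $\asymp1$, a subset of a ball $B_1$ of radius $O(2^{-s})$. The part coming from compatible $w'$ is mapped by $c_{S/4-s}$ into a ball $B_2$ of radius $O(2^{-s})$ about $p'$. By Theorem~\ref{thm:mix}, applied to bump functions for $B_1$ and $B_2$, the proportion of compatible $w'$ is
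\[
\ll2^{ns}\big(2^{-2ns}+2^{2s}\|c_{S/4-s}\|^{-\kappa}\big)\ll2^{-ns},
\]
provided that $\kappa'$ is small. The counting rule now gives $Q_\ell\lesssim I_\ell(s)+\frac14S\dim V_0-ns$, and \eqref{eq:avgfull} follows.

It remains to move forward to the time $\ell^*=t-s/4$. Redefine $K$ and $\Phi$ using $S=s/2$ and $\sigma=0$, and put $|\bs|=\sum_js_j\dim V_j$. By the counting rule,
\[
I_\ell(2S)\lesssim K_\ell(\bs)+2nS-|\bs|,\qquad K_{\ell^*}(\bs)\lesssim I_{\ell^*}(S)+|\bs|-nS.
\]
For each of the finitely many $\ell$ in \eqref{eq:avgfull}, iterating \eqref{eq:mono} with a new and much smaller step gives $\Phi_{\ell^*}\gtrsim\Phi_\ell-\eps S$. Therefore
\[
nS-I_{\ell^*}(S)\lesssim2nS-I_\ell(2S)+\eps S.
\]
Averaging over $\ell$ gives $I_{t-S/2}(S)\gtrsim(n-O(\eps))S$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equi}]
We may assume that $\int f\,dm_X=0$ and $\|f\|_{\Lip}\leq2$. Take $s$ from Lemma~\ref{lem:full} with $\eps=\min\{\alpha,\kappa\}/30$, and put $\theta=s/2$ and $\ell=t-\theta$. Then $a_tv(x)h(z)y=b_\theta h(r)y_\ell^0$, where now $r=2^\ell(z-z\ap\ell)$. On an atom of $\F_\ell$ the variables $r$ and $y_\ell^0$ are independent, and we define $\tilde f(y')=\E[f(b_\theta h(r)y')\mid\F_\ell]$. This function has Lipschitz constant $O(2^\theta)$. If $r'$ is an independent copy of $r$ on the atom, then \eqref{eq:spread} and Theorem~\ref{thm:mix} give
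\[
\|\tilde f\|_2^2=\E\int f\big(h(2^\theta(r-r'))y'\big)f(y')\,dm_X(y')\ll2^{o(t)-\alpha\theta/2}+2^{-\kappa\theta/2}.
\]
So $\|\tilde f\|_1\leq2^{-3\eps s}$. Outside a rare event, $p=P_s(y_\ell^0)$ has conditional probability at most $2^{-(n-2\eps)s}$, and the ball of radius $2^{-s-1}$ about $p$ has measure $\asymp2^{-ns}$. These balls are disjoint, and $\tilde f(y_\ell^0)$ is within $O(2^{\theta-s})$ of the mean of $\tilde f$ over the ball about $p$. Hence for some $c>0$,
\[
|\E f(a_tv(x)h(z)y)|\ll2^{2\eps s}2^{-3\eps s}+2^{-s/2}+2^{-ct}.
\]
This is the desired contradiction.
\end{proof}

\section{Cantor construction for the product set}

Fix $0<\delta\leq1$, put $\alpha=\delta/16$, and take $\eta$ from Theorem~\ref{thm:equi}. Let $\zeta=\eta/(8d+8)$, let $M\geq32/\eta$ be a multiple of $4$, and choose $M_1\in\N$ with $(1-1/M)^{M_1}\leq\alpha/2$.

\subsection{Windows}
Let $\nu$ be a compactly supported probability measure on $\R$ with $\nu(J)\ll|J|^{8\alpha}$, and put $f_x(s)=-\log\nu([x]_s)$. An interval of scales $[s,s']$ is \emph{slow} for $x$ if $f_x(s')-f_x(s)<\alpha(s'-s)$. A \emph{window} is an interval $I$ with integer endpoints and length divisible by $M$. It is \emph{good} for $x$ if none of its $M$ equal parts is slow. In that case
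\begin{equation}\label{eq:good}
f_x(s')-f_x(s)\geq\alpha(s'-s)-2|I|/M\qquad\text{for all integers $s\leq s'$ in }I.
\end{equation}
Let $\G_I(\nu)$ be the set of $x$ for which $I$ is good. For $T,w\in\N$ with
\begin{equation}\label{eq:w}
4\log T\leq w\leq\alpha M^{-M_1}T,
\end{equation}
let $\mathcal I(T,w)$ be the family of windows $[jwM^i,(j+1)wM^i]\subset[\alpha T,T]$ with $j\in\N$ and $1\leq i\leq M_1$. The next lemma is a simple multiscale decomposition of the kind used in \cite{KS}.

\begin{lemma}\label{lem:windows}
For $\nu$-almost every $x$, all large $T$ and all $w$ satisfying \eqref{eq:w}, the windows in $\mathcal I(T,w)$ that are good for $x$ have total length at least $\alpha T$.
\end{lemma}

\begin{proof}
For given integers $0\leq s\leq s'\leq T$, the inequality $f_x(s')-f_x(s)\leq s'-s+4\log T$ fails on a set of measure at most $T^{-4}$. By the Borel--Cantelli lemma we may assume that it always holds. In particular, $f_x$ increases by at most $2w$ on each interval $[jw,(j+1)w]\subset[0,T]$.

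The longest windows of $\mathcal I(T,w)$ tile an interval which omits at most $3\alpha T$ of $[0,T]$. Since $f_x(T)\geq8\alpha T-O(1)$, the increase of $f_x$ on this interval is at least $4\alpha T$. The maximal slow intervals of its $M$-adic subdivision, down to length $w$, account for at most $\alpha T$. A window that is not good has a slow part. So the portion covered neither by slow intervals nor by good windows has length at most $(1-1/M)^{M_1}T$, and accounts for at most $\alpha T$. The good windows thus account for at least $2\alpha T$, and so have total length at least $\alpha T$.
\end{proof}

\subsection{Good approximations inside a window}
Let $\mu=\prod_{i=1}^N\mu_i$ be a product of measures as above, let $F$ be admissible near its support, and put $\Lambda_\ell(x)=a_\ell u(F(x))\Z^{d+1}$. Implied constants may now depend on $\mu$ and $F$. On a cube of large level $\ell$ that meets the support, $\hgt\Lambda_\ell$ varies by a bounded factor. If $\hgt\Lambda_\ell(x)>R\geq1$, then there are $p\in\Z^d$ and $q\in\N$ with
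\begin{equation}\label{eq:dani}
\|qF(x)-p\|_\infty<2^{-\ell/(d+1)}/R,\qquad q<2^{\ell d/(d+1)}/R.
\end{equation}

Let $\Tc(R)$ be the set of lattices whose second minimum is at least $1$ and which contain a primitive vector $v=(v',v_{d+1})$ with $|v|\leq1/R$ and $|v'|\geq1/(8R)$. It is immediate that
\begin{equation}\label{eq:sep}
a_i\Tc(R)\cap\Tc(R)=\varnothing\qquad\text{for }3(d+1)<i\leq\log R.
\end{equation}
For $R\geq R_0(d)$, the set $\Tc(R)$ supports a function $0\leq f\leq1$ with $\|f\|_{\Lip}\ll1$ and $\int f\,dm_X\gg R^{-d-1}$. Indeed, in Siegel's unfolding the primitive vector $v$ is distributed by a multiple of Lebesgue measure, and the projection of the lattice along $v$ is a Haar-random lattice of covolume $1/|v|$. So the lattices with $|v|\leq1/(2R)$, $|v'|\geq1/(4R)$ and second minimum at least $2$ have measure $\gg R^{-d-1}$, and a fixed neighbourhood of them lies in $\Tc(R)$.

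\begin{lemma}\label{lem:local}
Let $I$ be a window of length $4t$ with $t$ large, let $\ell\geq2t$ be an integer in its first half, and let $R_0\leq R\leq2^{\zeta t}$. Let $E=\prod_iE_i$ with Borel sets $E_i\subset\G_I(\mu_i)$. Suppose that $D$ is a dyadic cube of level $\ell$ with $\mu(D\cap E)\geq2^{-\zeta t}\mu(D)>0$, and that $\hgt\Lambda_\ell\leq2^{\zeta t}$ at some point of $D$. Then
\[
\mu\{x\in D\cap E:\Lambda_{\ell+t}(x)\in\Tc(R)\}\gg R^{-d-1}\mu(D\cap E).
\]
\end{lemma}

\begin{proof}
Write $D=\prod_iD_i$ and start with $E_i'=D_i\cap E_i$, which has measure at least $2^{-\zeta t}\mu_i(D_i)$. As long as some dyadic $J\subset D_i$ of level at most $\ell+2t$ satisfies $0<\mu_i(E_i'\cap J)<2^{-2\zeta t}\mu_i(J)$, delete $J$ from $E_i'$. In total we delete at most $(2t+1)2^{-2\zeta t}\mu_i(D_i)$, so at least half of the mass survives. Let $\nu_i$ be the normalised restriction of $\mu_i$ to what is left. By \eqref{eq:good}, dyadic intervals $J'\subset J\subset D_i$ of level at most $\ell+2t$ satisfy
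\[
\nu_i(J')\leq2^{\eta t/2}(|J'|/|J|)^\alpha\nu_i(J).
\]

Let $x^*$ be the lower corner of $D$. By admissibility, $F'(x^*)=B\,\Pi\diag(\lambda_1,\dots,\lambda_N)$ with $B\in\mathrm{GL}_d(\R)$ and $|\lambda_i|\leq1$, where $B^{\pm1}$ and $\lambda_i^{-1}$ are bounded. If $x$ has law $\prod_i\nu_i$, then the variables $\xi_i=\lambda_i2^\ell(x_i-x_i^*)$ are independent and, for large $t$, are $(\alpha,\eta,t)$-spread with respect to the dyadic partitions of the $x_i$. The matrix $g=|\det B|^{-1/(d+1)}\diag(B,1)$ commutes with $a_t$ and acts on $X$ with bounded distortion. By Taylor's theorem $\Lambda_{\ell+t}(x)$ lies within $O(2^{t-\ell})$ of
\[
g\,a_tu(\Pi\xi)\,g^{-1}\Lambda_\ell(x^*).
\]
Apply Theorem~\ref{thm:equi} with base point $g^{-1}\Lambda_\ell(x^*)$ to the function $y\mapsto f(gy)$, with $f$ as above. The main term is $\gg R^{-d-1}\geq2^{-\eta t/8}$, and the error is $O(2^{-\eta t}+2^{-t})$.
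\end{proof}

\subsection{Mass distribution}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L=\lceil M^{M_1}/\alpha\rceil$, and suppose that
\[
0<\omega:=\tau-1/d\leq\min\{\zeta/L,\ \alpha\delta/(2d+2)\}.
\]
This defines $\tau_0$. Fix $\delta/2<\delta'<\dimH A$. By Frostman's lemma, a compact subset of $A$ carries a probability measure $\nu$ with $\nu(J)\ll|J|^{\delta'}$. Put $\mu=\nu^N$ and $b=N\delta'-(d+1)\omega/\alpha>0$.

\emph{A common window.} Take $T=Lw$ with $w\to\infty$. Then $\mathcal I(T,w)=\{wI:I\in\mathcal I\}$ for a fixed finite family $\mathcal I$. Pass to a subsequence of $w$ along which the indicator of each $\G_{wI}(\nu)$ converges weakly in $L^2(\nu)$, say to $\varphi_I$. By Lemma~\ref{lem:windows}, $\sum_I\varphi_I\geq1$ almost everywhere. So there are $I\in\mathcal I$ and a compact set $A'\subset A$ with $\nu(A')>0$ on which $\varphi_I\geq1/\#\mathcal I$. Let $\mu'$ be the restriction of $\mu$ to $(A')^N$, and let $E_T=(A'\cap\G_{wI}(\nu))^N$. For every dyadic cube $Q$ and all large $T$ in our subsequence,
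\begin{equation}\label{eq:common}
\mu(Q\cap E_T)\geq(2\#\mathcal I)^{-N}\mu'(Q).
\end{equation}

\emph{One level.} Write $wI=[\ell,\ell+4t]$, so that $\ell\geq\alpha T\geq4t$ and $t\geq w$. Put $R=2^{\omega T}\leq2^{\zeta t}$. Given a rational hyperplane $\mathcal H$, let $\U_T$ be the open set of $x$ such that $F(x)\notin\mathcal H$ and one of $\Lambda_\ell(x)$, $\Lambda_{\ell+t}(x)$ has height greater than $R/2$. The set $F^{-1}\mathcal H$ is locally a graph over $N-1$ coordinates, so it is $\mu$-null by Fubini's theorem.

Let $\mu'(Q)>0$. Call a cube $D\subset Q$ of level $\ell$ \emph{rich} if $\mu(D\cap E_T)\geq2^{-\zeta t}\mu(D)>0$. For large $T$, the rich cubes carry at least half of $\mu(Q\cap E_T)$. Each rich cube satisfies
\[
\mu'(D\cap\U_T)\gg R^{-d-1}\mu(D\cap E_T).
\]
This is trivial if $\hgt\Lambda_\ell>2^{\zeta t}$ throughout $D$, and follows from Lemma~\ref{lem:local} otherwise.

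Share the mass $\mu'(Q)$ among the rich cubes in proportion to $\mu(D\cap E_T)$. Within each $D$, choose finitely many dyadic cubes whose closures lie in $\U_T$ and which carry at least half of $\mu'(D\cap\U_T)$, and spread the share of $D$ over them in proportion to $\mu'$. By \eqref{eq:common}, the resulting measure $\mu_Q$ satisfies $\mu_Q(D')\ll\mu(D')$ for dyadic cubes of level at most $\ell$, and $\mu_Q(D')\ll R^{d+1}\mu(D')$ for all dyadic cubes. Since $R\leq2^{\omega\ell/\alpha}$, we obtain
\begin{equation}\label{eq:holder}
\mu_Q(Q)=\mu'(Q),\qquad\mu_Q(D')\leq C|D'|^b\quad\text{for every dyadic cube }D',
\end{equation}
with $C$ independent of $Q$, $T$ and $\mathcal H$.

\emph{Iteration.} Fix $0<\eps<b$ and list the rational hyperplanes as $\mathcal H_1,\mathcal H_2,\dots$. We construct measures $\phi_i\mu'$, where $\phi_i$ is a dyadic step function, which give every dyadic cube $D$ mass at most $C_0|D|^{b-\eps}$. Start with $\phi_0=1$ and a suitable $C_0$. Given $\phi_{i-1}$, choose a level $s$ on whose cubes it is constant and for which $C\|\phi_{i-1}\|_\infty2^{-\eps s}\leq C_0$. In each cube $Q$ of level $s$ replace $\mu'$ by $\mu_Q$, using $\mathcal H_i$ and a common large $T_i\geq i$, and keep the factor $\phi_{i-1}$. Cubes of level at most $s$ retain their mass, and smaller cubes satisfy the required bound by \eqref{eq:holder}.

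The supports of these measures are nested, and their intersection $\mathcal K\subset A^N$ carries any weak limit. By the mass distribution principle, $\dimH\mathcal K\geq b-\eps$. If $x\in\mathcal K$, then $F(x)$ is totally irrational and $\hgt\Lambda_\ell(x)>2^{\omega\ell-1}$ for arbitrarily large $\ell$. For such $\ell$, \eqref{eq:dani} gives $q\leq2^{\ell d/(d+1)}$ and
\[
\|qF(x)-p\|_\infty<2^{1-\omega\ell-\ell/(d+1)}\leq q^{-1/d-\omega}.
\]
Thus $F(x)\in\W_d^*(\tau)$. Letting $\eps\to0$ and $\delta'\to\dimH A$ completes the proof.
\end{proof}

\section{The divergence theorem}

\begin{proof}[Proof of Theorem~\ref{thm:div}]
Let $T_j=\lceil2/\alpha\rceil^j$, so that the blocks $[\alpha T_j,T_j]$ are disjoint, and define $R_j$ by
\[
R_j^{-d-1}=\min\{2^{T_j}\psi(2^{T_j})^d,\ 1/T_j\}.
\]
Two applications of Cauchy condensation give $\sum_jT_jR_j^{-d-1}=\infty$. This remains true if we keep only the $j$ with $R_j\leq T_j$, as we now do. For a large $j_0$, let $Z$ be the set of $x$ with $\hgt\Lambda_\ell(x)\leq R_j$ for all $j\geq j_0$ and all integers $\ell\in[\alpha T_j,T_j]$. By \eqref{eq:dani} and the monotonicity of $q\psi(q)^d$, every $x$ with $F(x)\notin\W_d(\psi)$ lies in $Z$ once $j_0$ is large enough. It therefore suffices to bound $\mu(Z)$ independently of $j_0$.

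Let $C_1$ exceed the factor by which $\hgt\Lambda_\ell$ can vary on a cube of level $\ell$. Put $w_j=\lceil C_2\log T_j\rceil$, with $C_2\geq4$ so large that $C_1R_j\leq2^{\zeta w_j}$. Write $\mathcal I_j=\mathcal I(T_j,w_j)$ and $\G_I=\prod_i\G_I(\mu_i)$. For $I\in\mathcal I_j$ of length $4t$ and an integer $\ell$ in its first half, let
\[
B_{I,\ell}=\{x\in\operatorname{supp}\mu:[x]_\ell\cap Z\neq\varnothing,\ \Lambda_{\ell+t}(x)\in\Tc(C_1R_j)\}.
\]
Summing Lemma~\ref{lem:local} over the cubes that meet $Z$ gives
\[
\mu(B_{I,\ell})\gg R_j^{-d-1}\big(\mu(Z\cap\G_I)-2^{-\zeta t}\big).
\]

The sets $B_{I,\ell}$ have bounded overlap. To see this, fix $x$ and take $B_{I,\ell}\ni x$ with $\ell+t$ least. The cube $[x]_{\ell+t}$ misses $Z$, so any $B_{I',\ell'}\ni x$ has $\ell'<\ell+t\leq\ell'+t'$. Hence $I'$ lies in the same block, and $\ell'+t'$ is within $O(w_j)=O(\log R_j)$ of $\ell+t$. By \eqref{eq:sep} only $O(1)$ values of $\ell'+t'$ can occur, and each comes from at most $M_1$ pairs $(I',\ell')$.

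It follows that $\sum\mu(B_{I,\ell})<\infty$. Since $\sum_jT_jR_j^{-d-1}$ diverges and $\sum_{I\in\mathcal I_j}|I|\leq M_1T_j$, we conclude that
\begin{equation}\label{eq:liminf}
\liminf_{j\to\infty}\frac1{M_1T_j}\sum_{I\in\mathcal I_j}|I|\,\mu(Z\cap\G_I)=0.
\end{equation}

In case i), Lemma~\ref{lem:windows} and H\"older's inequality give, for large $j$,
\[
\frac1{M_1T_j}\sum_{I\in\mathcal I_j}|I|\,\mu_1(\G_I(\mu_1))^N\geq c:=\Big(\frac\alpha{2M_1}\Big)^N.
\]
Together with \eqref{eq:liminf} this forces $\mu(Z)\leq1-c$.

In case ii), let $\delta_i\geq\delta$ be the dimension of $\mu_i$. Only $O(2^{\delta_is})$ intervals of level $s$ have positive mass, so $f_x(s)>\delta_is+s'$ on a set of $\mu_i$-measure $O(2^{-s'})$. Also $f_x(s)\geq\delta_is-O(1)$ everywhere. Hence a given interval of scales of length at least $w_j$ is slow with probability $O(2^{-\alpha w_j})$. Thus $\mu(\G_I)\to1$ uniformly over $I\in\mathcal I_j$, and \eqref{eq:liminf} forces $\mu(Z)=0$.
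\end{proof}

\begin{thebibliography}{99}
\bibitem{AG} G. Aggarwal and A. Gorodnik, \emph{Cone upgrade for effective equidistribution and weighted Khintchine--Schmidt theorem on fractals}, arXiv:2609.04953.
\bibitem{BH} T. B\'enard and W. He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, preprint, 2024.
\bibitem{BHZ1} T. B\'enard, W. He and H. Zhang, \emph{Khintchine dichotomy for self-similar measures}, J. Amer. Math. Soc. 39 (2026), 587--623.
\bibitem{BHZ2} T. B\'enard, W. He and H. Zhang, \emph{Khintchine dichotomy and Schmidt estimates for self-similar measures on $\R^d$}, arXiv:2508.09076.
\bibitem{Bou} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010), 193--236.
\bibitem{Chen} S. Chen, \emph{The Hausdorff dimension of the intersection of $\psi$-well approximable numbers and self-similar sets}, preprint.
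\bibitem{DJ} S. Datta and S. Jana, \emph{On Fourier asymptotics and effective equidistribution}, arXiv:2407.11961.
\bibitem{EV} P. Erd\H os and B. Volkmann, \emph{Additive Gruppen mit vorgegebener Hausdorffscher Dimension}, J. Reine Angew. Math. 221 (1966), 203--208.
\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998), 93--141.
\bibitem{Hall} M. Hall, \emph{On the sum and product of continued fractions}, Ann. of Math. 48 (1947), 966--993.
\bibitem{He} W. He, \emph{Orthogonal projections of discretized sets}, J. Fractal Geom. 7 (2020), 271--317.
\bibitem{HL} Y. He and L. Liao, \emph{Hausdorff dimension of $\tau$-approximable points on self-similar sets in $\R^d$}, arXiv:2608.15686.
\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012), 1001--1059.
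\bibitem{HSW} M. Hussain, J. Schleischitz and B. Ward, \emph{Cartesian product of $\psi$-badly approximable sets}, arXiv:2611.33553.
\bibitem{KS} T. Keleti and P. Shmerkin, \emph{New bounds on the dimensions of planar distance sets}, Geom. Funct. Anal. 29 (2019), 1886--1948.
\bibitem{KL} O. Khalil and M. Luethi, \emph{Random walks, spectral gaps, and Khintchine's theorem on fractals}, Invent. Math. 232 (2023), 713--831.
\bibitem{KM} D. Kleinbock and G. Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. 138 (1999), 451--494.
\bibitem{LSV} J. Levesley, C. Salp and S. Velani, \emph{On a problem of K. Mahler: Diophantine approximation and Cantor sets}, Math. Ann. 338 (2007), 97--118.
\bibitem{Myc} J. Mycielski, \emph{Algebraic independence and measure}, Fund. Math. 61 (1967), 165--169.
\bibitem{Shao} L. Shao, \emph{Khintchine dichotomy for images of self-similar measures and almost random walks}, arXiv:2610.13099.
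\bibitem{Tri} C. Tricot, \emph{Two definitions of fractional dimension}, Math. Proc. Cambridge Philos. Soc. 91 (1982), 57--74.
\bibitem{WW} B. Wang and J. Wu, \emph{Hausdorff dimension of the Cartesian product of limsup sets in Diophantine approximation}, Trans. Amer. Math. Soc. 377 (2024).
\bibitem{Yu} H. Yu, \emph{Rational points near self-similar sets}, preprint, 2021.
\bibitem{Zhang} H. Zhang, \emph{On effective equidistribution for product-type self-affine measures}, arXiv:2610.22001.
\end{thebibliography}

\end{document}
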